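\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\newtheorem*{mainthm}{Main theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{definition}{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
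\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\rM}{\mathrm{M}}
\newcommand{\core}{\mathrm{c}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\sg}{\mathrm{s}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}

\begin{document}

\title{Lebesgue decomposition of free Araki--Woods factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An orthogonal representation $U$ of $\R$ splits into a singular part $U_\sg$ and an absolutely continuous part $U_\ac$. We determine what the free Araki--Woods factor $\Gamma(U)$ remembers of this splitting. When $U_\ac \neq 0$, a complete invariant for $\Gamma(U)$ is the stable isomorphism class of $\Gamma(U_\sg)$, except that $\dim U_\sg = 0$ and $\dim U_\sg = 1$ give the same factor. This reduces the classification of all free Araki--Woods factors to the case of singular spectrum. The exception comes from a general absorption theorem: the free Araki--Woods factor of the regular representation is isomorphic with its free product with any amenable von Neumann algebra.
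\end{abstract}

\subjclass[2020]{46L10, 46L54, 46L36}
\keywords{Free Araki--Woods factors; Type ${\rm III}$ factors; Free products; Random matrices}

\maketitle

\section{Introduction}

By the work of Connes, Krieger and Haagerup \cite{Co75, Kr75, Ha85}, the amenable factors with separable predual are classified, and exactly one of them has type ${\rm III_1}$. Beyond amenability, the natural test case for a classification is the family of free Araki--Woods factors $\Gamma(U)$, which Shlyakhtenko \cite{Sh96} attached to the orthogonal representations $U$ of $\R$. Much is known about their subalgebras. They have no Cartan subalgebra \cite{HR10}, and Boutonnet, Houdayer and Vaes \cite{BHV15} showed that they are strongly solid (see \cite{Is26} for the $q$-deformed case). These properties hold for every $U$, so they leave open the basic question: when is $\Gamma(U)$ isomorphic with $\Gamma(V)$?

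For nontrivial almost periodic representations, the group generated by the eigenvalues is a complete invariant \cite{Sh96}. For trivial representations the question is the free group factor problem, which was recently settled in \cite{OA26}. Some other examples can be told apart by Connes's $\tau$-invariant or by the free entropy of the continuous core \cite{Sh97b, Sh02, Ha15}. The closest predecessor of this paper is the work of Houdayer, Shlyakhtenko and Vaes \cite{HSV16}. They proved that if the spectral measure $\mu$ of $U$ has an atom different from $0$, then $\Gamma(U)$ remembers its free quasi-free state, and hence the joint measure class of the convolution powers $\mu^{*k}$, $k \geq 1$. Their method needs a state with nonamenable centralizer. As they show, there is no such state when the almost periodic part of $U$ has dimension at most one.

We make no assumption on eigenvalues and use instead the Lebesgue decomposition of the spectral measure. Throughout, representations act on separable Hilbert spaces and von Neumann algebras have separable predual.

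\begin{definition}
For an orthogonal representation $U$ of $\R$, we write $U = U_\sg \oplus U_\ac$, where the spectral measure of $U_\sg$ is singular (atoms are allowed) and that of $U_\ac$ is absolutely continuous with respect to the Lebesgue measure. Two von Neumann algebras $P$ and $Q$ are \emph{stably isomorphic} if $P \ovt \rB(\ell^2) \cong Q \ovt \rB(\ell^2)$.
\end{definition}

The algebra $\Gamma(U_\sg)$ is abelian when $\dim U_\sg \leq 1$ and is a nonamenable factor otherwise.

\begin{mainthm}
Let $U$ and $V$ be orthogonal representations of $\R$ with $U_\ac \neq 0$. Then $\Gamma(U) \cong \Gamma(V)$ if and only if $V_\ac \neq 0$ and one of the following holds.
\begin{itemize}
\item[$(1)$] $\dim U_\sg \leq 1$ and $\dim V_\sg \leq 1$.
\item[$(2)$] $\dim U_\sg \geq 2$, $\dim V_\sg \geq 2$, and $\Gamma(U_\sg)$ is stably isomorphic with $\Gamma(V_\sg)$.
\end{itemize}
In case $(2)$, for every isomorphism $\pi : \Gamma(V) \to \Gamma(U)$, some nonzero corner of $\pi(\Gamma(V_\sg))$ is conjugate to a corner of $\Gamma(U_\sg)$ by a partial isometry in $\Gamma(U)$.
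\end{mainthm}

So the isomorphism problem for arbitrary representations is equivalent to the stable isomorphism problem for singular ones. We do not solve the latter, which remains open for singular continuous spectrum.

Case (1) shows that the conclusion of \cite{HSV16} fails in general. If $\lambda$ is the regular representation and $1$ the trivial one, then
$$\Gamma(\lambda \oplus 1) \cong \Gamma(\lambda) \; ,$$
although the two joint measure classes differ and no isomorphism can preserve the free quasi-free states. Much more is true. We prove in Theorem \ref{thm.absorb} that
$$(P,\psi) * \Gamma(\lambda) \cong \Gamma(\lambda)$$
for \emph{every} amenable von Neumann algebra $P$, of any type, and every faithful normal state $\psi$ on $P$. We also deduce that $\Gamma(\lambda)$ is the only free Araki--Woods factor whose continuous core is $\rL(\F_\infty) \ovt \rB(\ell^2)$ (Corollary \ref{cor.core}).

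Both halves of the proof take place in the continuous core. Shlyakhtenko \cite{Sh97a, Sh97b} described the core of $\Gamma(U)$ by operator valued semicircular systems. It follows from this description that the core of $Q * \Gamma(\lambda)$, with its dual action, is a functor of the core of $Q$ and does not involve any state. A unitary of $Q$ therefore gives an automorphism of $Q * \Gamma(\lambda)$, and this automorphism hardly moves the free generators when the unitary almost preserves the state. The transitivity theorem of Connes and St{\o}rmer \cite{CS76} provides enough such unitaries to run an Elliott intertwining argument. This is done in Section \ref{sec.absorb}.

For the converse, we have to locate $\Gamma(V_\sg)$ inside $\Gamma(U)$. The core of $\Gamma(V_\sg)$ is generated by elements that are singular over an abelian subalgebra, and such elements have very few matricial microstates \cite{Vo95, Sh02, Ha15}. Hayes \cite{Ha20} discovered how to turn a lack of microstates into amenability, through concentration of measure and a strong convergence statement that was later proved in \cite{BC22}. In Section \ref{sec.singular}, we adapt his argument to a free product $\cN * \rL(\F_\infty)$. The random matrices then produce a bimodule carrying creation operators. Its Wold decomposition has two pieces: one forces amenability and the other forces an intertwining into $\cN$. In Section \ref{sec.main}, we return to type ${\rm III}$ by the criterion of \cite{HSV16} for the conjugacy of states.

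\section{Preliminaries}

\subsection{Continuous cores}

We refer to \cite[Chapters X and XII]{Ta03}. A \emph{scaled algebra} is a von Neumann algebra $\cQ$ with a faithful normal semifinite trace $\Tr$ and a continuous action $(\theta_s)_{s \in \R}$ such that $\Tr \circ \theta_s = e^{-s} \Tr$. Then $\widehat\theta_s = e^{s/2} \theta_s$ is a unitary group on $\rL^2(\cQ)$. Isomorphisms and inclusions of scaled algebras are required to be unital, trace preserving and equivariant.

The continuous core $\core(M)$ of a von Neumann algebra $M$, with its dual action, is a scaled algebra that depends only on $M$, and $M = \core(M)^\theta$. It is a factor if and only if $M$ is a factor of type ${\rm III_1}$, and it is amenable if and only if $M$ is amenable. A faithful normal conditional expectation $M \to P$ gives an inclusion $\core(P) \subset \core(M)$.

Each faithful normal positive functional $\psi$ on $M$ gives a unitary group $\lambda_\psi(t) \in \core(M)$ implementing $\sigma^\psi$. It generates $\rL_\psi(\R) \cong \rL^\infty(\R)$, on which $\Tr$ is semifinite and equivalent with the Lebesgue measure, and on which $\theta$ acts by translation. When $\psi$ is a state, we have
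\begin{equation}\label{eq.norm}
\|x b\|_2^2 = \psi(x^* x) \, \|b\|_2^2 \quad\text{for all } x \in M , \; b \in \rL_\psi(\R) \cap \rL^2(\core(M)) \; ,
\end{equation}
and the elements $xb$ span a dense subspace of $\rL^2(\core(M))$. The core of a free product is the free product of the cores, amalgamated over $\rL(\R)$ \cite{Ue98}.

\subsection{Free Araki--Woods factors}

Let $U$ be an orthogonal representation of $\R$. We write $\Gamma(U)$ for the von Neumann algebra of \cite{Sh96}, and always equip it with its free quasi-free state $\vphi_U$. It acts on the full Fock space of the complexified representation space and is generated by the operators $W(\xi) = \ell(\xi) + \ell(\xi)^*$, where $\xi$ runs through a certain invariant real subspace $K_U$. The modular group satisfies $\sigma_t^{\vphi_U}(W(\xi)) = W(U_t \xi)$, and $\Gamma(U \oplus V) = \Gamma(U) * \Gamma(V)$. If $\dim U \geq 2$, then $\Gamma(U)$ is a nonamenable factor, and it has type ${\rm III_1}$ when $U_\ac \neq 0$ (see \cite{Va04}). We put
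$$N = \Gamma(\lambda^{\oplus \infty}) \; .$$

\subsection{Operator valued circular systems}\label{sec.circular}

The following construction and its properties are due to Shlyakhtenko \cite{Sh97a, Sh97b}. Let $(\cQ,\Tr)$ be semifinite and let $\cL$ be a $\cQ$-$\cQ$-bimodule, with conjugate $\overline{\cL}$. On the Fock space
$$\rL^2(\cQ) \oplus \bigoplus_{m \geq 1} (\cL \oplus \overline{\cL})^{\ot_\cQ m} \; ,$$
the algebra $\cQ$ and the operators $C(\xi) = \ell(\xi) + \ell(\overline{\xi})^*$, for $\xi \in \cL$ left and right bounded, generate a von Neumann algebra $\Phi(\cQ,\cL)$. It has a canonical trace extending $\Tr$, and the Fock space is its $\rL^2$-space. We have
\begin{equation}\label{eq.Phi}
\begin{split}
\Phi(\cQ,\cL_1) *_\cQ \Phi(\cQ,\cL_2) &= \Phi(\cQ,\cL_1 \oplus \cL_2) \; ,\\
\cQ_1 *_\cQ \Phi(\cQ,\cL) &= \Phi\bigl(\cQ_1, \rL^2(\cQ_1) \ot_\cQ \cL \ot_\cQ \rL^2(\cQ_1)\bigr)
\end{split}
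\end{equation}
for every trace preserving inclusion $\cQ \subset \cQ_1$.

When $\cQ$ is scaled, we call $\cL$ \emph{equivariant} if it carries a unitary group $(u_s)$ with $u_s(a \xi b) = \theta_s(a) u_s(\xi) \theta_s(b)$. Then $\theta_s(C(\xi)) = e^{-s/2} C(u_s \xi)$ turns $\Phi(\cQ,\cL)$ into a scaled algebra. Isomorphic equivariant bimodules give isomorphic scaled algebras, and the identifications \eqref{eq.Phi} are equivariant.

Put $B = \rL(\R) = \core(\C)$. If $U$ is the orthogonal representation underlying a unitary representation $(U^+,H)$, then
\begin{equation}\label{eq.coreFAW}
\core(\Gamma(U)) = \Phi(B, H \ot \rL^2(B))
\end{equation}
as scaled algebras. Here the generator $\lambda(t)$ of $B$ acts on the left by $U^+_t \ot \lambda(t)$, the algebra $B$ acts on the right on the second factor, and $u_s = 1 \ot \widehat\theta_s$. Indeed, the $\rL^2$-space of the crossed product is the Fock space of this bimodule.

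\subsection{Popa's intertwining and the conjugacy of states}

Let $\cP \subset \cM$ be a trace preserving inclusion of semifinite von Neumann algebras, $r \in \cM$ a finite trace projection and $D \subset r \cM r$ a von Neumann subalgebra. Following \cite{Po03}, we write $D \prec_\cM \cP$ if there is no net of unitaries $w_i \in D$ with $\|\rE_\cP(y^* w_i x)\|_2 \to 0$ for all $x,y \in \cM$. When $\cM$ is finite, this holds if and only if $D' \cap r \langle \cM, e_\cP \rangle r$ contains a nonzero projection of finite trace.

\begin{thm}[{\cite[Theorem 3.1]{HSV16}}]\label{thm.HSV}
Let $\rE_P : M \to P$ be a faithful normal conditional expectation, $\psi$ a faithful normal state on $M$ and $q \in M^\psi$ a nonzero projection. Assume that $\rL_\psi(\R) q r \prec_{\core(M)} \core(P)$ for some nonzero finite trace projection $r \in \rL_\psi(\R)$. Then there are a faithful normal positive functional $\chi$ on $P$ and a nonzero partial isometry $v \in M$ such that $v^* v \in q M^\psi q$ and $v \lambda_\psi(t) = \lambda_\chi(t) v$ for all $t \in \R$.
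\end{thm}

\subsection{Singular elements}

Let $(\cM,\Tr)$ be semifinite and let $A_i = \rL^\infty(Z_i,\mu_i)$, $i=1,2$, be abelian subalgebras on which $\Tr$ is semifinite and given by $\mu_i$. The \emph{spectral measure} of $\zeta \in \rL^2(\cM)$ is the measure on $Z_1 \times Z_2$ that gives mass $\|1_{Y_1} \zeta 1_{Y_2}\|_2^2$ to $Y_1 \times Y_2$. We call $x \in \cM$ \emph{$(A_1,A_2)$-singular} if, for every finite trace projection $r \in A_2$, the spectral measure of $xr$ is singular with respect to $\mu_1 \times \mu_2$. When $A_1 = A_2 = A$, we say that $x$ is \emph{$A$-singular}.

\section{Free absorption of amenable von Neumann algebras}\label{sec.absorb}

The aim of this section is the following result.

\begin{thm}\label{thm.absorb}
Let $P$ be an amenable von Neumann algebra with a faithful normal state and let $U \neq 0$ be an absolutely continuous representation. Then $P * \Gamma(U) \cong N$.
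\end{thm}

\subsection{A functorial description of the free product with $N$}

For a semifinite $(\cQ,\Tr)$ and a countable set $I$, put
$$\cF_I(\cQ) = \Phi\bigl(\cQ, (\rL^2(\cQ) \ot \rL^2(\cQ))^{\oplus I}\bigr) \quad\text{and}\quad \cF(\cQ) = \cF_\N(\cQ) \; .$$
When $\cQ$ is scaled, we give the coarse bimodule the flow $\widehat\theta_s \ot \widehat\theta_s$. We write $a C_i b$ for the generator given by $a \ot b$ in the $i$-th summand. For a tracial state, the $C_i$ are free circular elements that are free from $\cQ$, so that $\cF(\cQ) = \cQ * \rL(\F_\infty)$.

By \eqref{eq.Phi}, for every trace preserving inclusion $\cQ \subset \cQ_1$ we have
\begin{equation}\label{eq.iterate}
\cF_I(\cQ_1) = \cF_I(\cQ) *_\cQ \cQ_1 \quad\text{and}\quad \cF_I(\cF_J(\cQ)) = \cF_{I \sqcup J}(\cQ) \; .
\end{equation}
The Fock space takes the form
\begin{equation}\label{eq.Fock}
\rL^2(\cF_I(\cQ)) = \bigoplus_{m \geq 0} \ell^2((I \sqcup I)^m) \ot \rL^2(\cQ)^{\ot (m+1)} \; ,
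\end{equation}
compatibly with inclusions $\cQ \subset \cQ_1$. A trace preserving automorphism $\alpha$ of $\cQ$ extends to the automorphism $\cF_I(\alpha)$ that sends $a C_i b$ to $\alpha(a) C_i \alpha(b)$. It acts by $1 \ot \alpha^{\ot (m+1)}$ on \eqref{eq.Fock}, and it is equivariant when $\alpha$ is. Finally,
\begin{equation}\label{eq.amplify}
\cF(\cQ \ovt \rB(\ell^2)) \cong \cF(\cQ) \ovt \rB(\ell^2) \; ,
\end{equation}
equivariantly and identically on $\cQ \ovt \rB(\ell^2)$. Indeed, the corner given by $e_{11}$ is generated by $\cQ$ and the elements $(a \ot e_{1k}) C_i (b \ot e_{l1})$, which form a circular system of the same kind indexed by the triples $(i,k,l)$.

\begin{prop}\label{prop.functor}
Let $Q$ be a von Neumann algebra with a faithful normal state, put $\cQ = \core(Q)$ and let $U$ be an absolutely continuous representation.
\begin{itemize}
\item[$(1)$] We have $\core(Q * N) = \cQ *_B \cF(B) = \cF(\cQ)$.
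\item[$(2)$] If $U \neq 0$, there is an isomorphism of scaled algebras $\core(Q * \Gamma(U)) \cong \cF(\cQ)$ that is the identity on $\cQ$.
\item[$(3)$] $Q * N$ is a type ${\rm III_1}$ factor. Up to isomorphism, it depends only on the stable isomorphism class of $Q$, and not on the state.
\end{itemize}
\end{prop}

\begin{proof}
(1) Consider the bimodule in \eqref{eq.coreFAW} when $U^+$ is the regular representation. It is $\rL^2(\R^2)$, where $\lambda(t)$ acts by $e^{\mathrm{i}t(x+y)}$ on the left and by $e^{\mathrm{i}tx}$ on the right, and where the flow translates $x$. In the coordinates $(x+y,x)$, this is the equivariant bimodule $\rL^2(B) \ot \rL^2(B)$. So $\core(N) = \cF(B)$, and (1) follows from \eqref{eq.iterate}.

(2) Write $U = U_1 \oplus U_2$ with both summands nonzero and put $Q_1 = Q * \Gamma(U_1)$. By \cite{Ue10}, $Q_1$ is a factor of type ${\rm III_1}$, so that $\cQ_1 = \core(Q_1)$ is a ${\rm II_\infty}$ factor. The representation $U_2$ underlies a unitary representation that is contained in a multiple of the regular one. By the proof of (1) and by \eqref{eq.Phi}, we get that $\core(Q_1 * \Gamma(U_2)) = \Phi(\cQ_1,\cL)$, where $\cL$ is a nonzero equivariant subbimodule of $\cH = (\rL^2(\cQ_1) \ot \rL^2(\cQ_1))^{\oplus \N}$.

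The bimodule endomorphisms of $\cH$ form the ${\rm II_\infty}$ factor $\cD = \cQ_1\op \ovt \cQ_1 \ovt \rB(\ell^2)$. The flow acts on $\cD$ by $\beta_s = \theta_s\op \ot \theta_s \ot \id$, which scales the trace by $e^{-2s}$. Hence $\cD \rtimes_\beta \R$ is a type ${\rm III}$ factor \cite[Section XII.1]{Ta03}. The unitaries $1 \ot \lambda(t) \ot 1$ show that $\beta$ is a dual action, so that $\cD \rtimes_\beta \R \cong \cD^\beta \ovt \rB(\rL^2(\R))$. Thus $\cD^\beta$ is a type ${\rm III}$ factor, and the projection onto $\cL$ is equivalent with $1$ in $\cD^\beta$. This means that $\cL \cong \cH$ equivariantly. Since $U_1 \oplus \lambda^{\oplus \infty} \cong \lambda^{\oplus\infty}$, we find
$$\core(Q * \Gamma(U)) \cong \cF(\cQ_1) = \core(Q_1 * N) \cong \core(Q * N) = \cF(\cQ) \; .$$

(3) The type is again given by \cite{Ue10}. By (1), we have $Q * N = \cF(\core(Q))^\theta$, which does not involve the state. By \eqref{eq.amplify}, $(Q \ovt \rB(\ell^2)) * N \cong (Q * N) \ovt \rB(\ell^2) \cong Q * N$.
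\end{proof}

\subsection{Moving an amenable subalgebra into a type ${\rm III_1}$ subfactor}

We recall a standard approximation property. Only the abelian case, where it is obvious, is needed for the main theorem.

\begin{lem}\label{lem.fd}
Let $P$ be amenable and $\psi$ a faithful normal state on $P$. There are finite dimensional unital subalgebras $F_n \subset P$ and faithful normal conditional expectations $\rE_n : P \to F_n$ such that $\|\psi \circ \rE_n - \psi\| \to 0$ and $\|\rE_n(x) - x\|_\psi \to 0$ for all $x \in P$.
\end{lem}

\begin{proof}
By \cite{Co75, Kr75, Ha85} and disintegration over the center, $P$ is the von Neumann algebra of a hyperfinite nonsingular equivalence relation $\cR$. Write $\cR$ as an increasing union of finite subrelations. This gives an increasing sequence of finite type ${\rm I}$ subalgebras $P_k$ with dense union, and conditional expectations onto the $P_k$ that preserve a common faithful normal state. Each $P_k$ is in turn generated by an increasing sequence of finite dimensional subalgebras, with trace preserving conditional expectations. By martingale convergence, each of these sequences of expectations tends to the identity, pointwise strongly on the algebra and pointwise in norm on the predual. We compose them and pass to a diagonal sequence.
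\end{proof}

\begin{lem}\label{lem.move}
Let $Q$ be a type ${\rm III_1}$ factor with a faithful normal state $\psi$. Let $P, Q_0 \subset Q$ be the ranges of $\psi$-preserving conditional expectations $\rE_P$ and $\rE_0$. Assume that $P$ is amenable and that $Q_0$ is a type ${\rm III_1}$ factor. Then there are unitaries $u_n \in Q$ such that, in $\rL^2(\core(Q))$,
\begin{itemize}
\item[$(1)$] $\|u_n \zeta u_n^* - \zeta\|_2 \to 0$ for all $\zeta \in \rL^2(\rL_\psi(\R))$;
\item[$(2)$] the distance from $\zeta$ to $u_n \rL^2(\core(Q_0)) u_n^*$ tends to $0$ for all $\zeta \in \rL^2(\core(P))$.
\end{itemize}
\end{lem}

\begin{proof}
We use the theorem of Connes and St{\o}rmer \cite{CS76}: the unitary orbit of a normal state on a type ${\rm III_1}$ factor is norm dense in the normal state space.

Take $F_n$ and $\rE_n$ as in Lemma \ref{lem.fd}, fix $n$ and put $\psi_n = \psi \circ \rE_n \circ \rE_P$. Choose matrix units $(e^k_{ij})$ for $F_n$ in which the density of $\psi|_{F_n}$ is diagonal, and put $\gamma^k_i = \psi(e^k_{ii})$. There are normal states $\chi_k$ on $e^k_{11} Q e^k_{11}$ such that
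$$\psi_n(y) = \sum_{k,i} \gamma^k_i \, \chi_k(e^k_{1i} \, y \, e^k_{i1}) \quad\text{for all } y \in Q \; .$$
Since $Q_0$ is of type ${\rm III}$, it contains a unital copy $(f^k_{ij})$ of these matrix units. Choose normal states $\chi'_k$ on $f^k_{11} Q_0 f^k_{11}$ and define a normal state on $Q_0$ by
$$\omega(y) = \sum_{k,i} \gamma^k_i \, \chi'_k(f^k_{1i} \, y \, f^k_{i1}) \; .$$
After conjugating all these data by a unitary of $Q_0$, we may assume that $\|\omega - \psi|_{Q_0}\| < 1/n$, and thus $\|\omega \circ \rE_0 - \psi\| < 1/n$. Applying the same theorem to corners of $Q$, we find partial isometries $v_k \in Q$ with $v_k^* v_k = f^k_{11}$, $v_k v_k^* = e^k_{11}$ and $\|\chi_k \circ \Ad v_k - \chi'_k \circ \rE_0\| < 1/n$ on $f^k_{11} Q f^k_{11}$.

The unitary $u_n = \sum_{k,i} e^k_{i1} v_k f^k_{1i}$ satisfies $u_n f^k_{ij} u_n^* = e^k_{ij}$ and $\|\psi_n \circ \Ad u_n - \omega \circ \rE_0\| \leq 1/n$. Therefore
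$$F_n \subset u_n Q_0 u_n^* \quad\text{and}\quad \|\psi \circ \Ad u_n - \psi\| \leq \|\psi - \psi_n\| + 2/n \to 0 \; .$$

By the continuity of Connes cocycles \cite[Theorem IX.1.19]{Ta03}, $u_n \lambda_\psi(t) u_n^* \to \lambda_\psi(t)$ strongly for all $t$. So $u_n b u_n^* \to b$ strongly for every continuous compactly supported function $b \in \rL_\psi(\R)$. Since $b$ is integrable and $\|u_n b u_n^*\|_2 = \|b\|_2$, the convergence holds in $\|\cdot\|_2$. This proves (1).

For such $b$ and for $x \in P$, the element $\rE_n(x) \, u_n b u_n^*$ belongs to $u_n \core(Q_0) u_n^*$. By \eqref{eq.norm}, its distance to $xb$ is at most $\|x\| \, \|u_n b u_n^* - b\|_2 + \|\rE_n(x) - x\|_\psi \|b\|_2$, which tends to $0$. This proves (2).
\end{proof}

\subsection{The intertwining argument}

The next lemma is a version of Elliott's one-sided intertwining argument (compare \cite[Proposition 2.3.5]{Ro02}).

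\begin{lem}\label{lem.elliott}
Let $\cM_0 \subset \cM$ be an inclusion of scaled algebras. Assume that for all finite subsets $S \subset \rL^2(\cM_0)$, $T \subset \rL^2(\cM)$ and all $\eps > 0$, there is an automorphism $\alpha$ of the scaled algebra $\cM$ such that $\|\alpha(\zeta) - \zeta\|_2 < \eps$ for all $\zeta \in S$ and such that every element of $T$ lies at distance less than $\eps$ from $\alpha(\rL^2(\cM_0))$. Then $\cM_0 \cong \cM$ as scaled algebras.
\end{lem}

\begin{proof}
Take dense sequences $(\zeta_k)$ in $\rL^2(\cM_0)$ and $(\eta_k)$ in $\rL^2(\cM)$. We inductively choose automorphisms $\alpha_n$ and vectors $\zeta_{k,n} \in \rL^2(\cM_0)$, $k \leq n$, with the following properties, where $\gamma_n = \alpha_1 \circ \cdots \circ \alpha_n$.
\begin{itemize}
\item $\alpha_n$ moves each $\zeta_k$ with $k \leq n$, and each $\zeta_{k,m}$ with $k \leq m < n$, by less than $2^{-n}$.
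\item $\|\alpha_n(\zeta_{k,n}) - \gamma_{n-1}^{-1}(\eta_k)\|_2 < 2^{-n}$ for all $k \leq n$.
\end{itemize}
The restrictions of the $\gamma_n$ to $\rL^2(\cM_0)$ converge strongly to an isometry $\gamma$. Since $\|\gamma(\zeta_{k,n}) - \eta_k\|_2 \leq 2^{1-n}$, the isometry $\gamma$ is onto. It intertwines the flows and the adjoint operations. For $a \in \cM_0 \cap \rL^2(\cM_0)$, the sequence $\gamma_n(a)$ is bounded in operator norm, so that $\gamma(a) \in \cM$ and $\gamma(a \zeta) = \gamma(a) \gamma(\zeta)$ for all $\zeta$. Hence $\gamma \cM_0 \gamma^* \subset \cM$. The same holds for the right actions, which are the commutants. So $\Ad \gamma$ is the required isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.absorb}]
Put $\cP = \core(P)$ and let $B \subset \cP$ be the copy of $\rL(\R)$ given by the state. By Proposition \ref{prop.functor}, it suffices to verify the hypothesis of Lemma \ref{lem.elliott} for $\cM_0 = \cF(B) \subset \cM = \cF(\cP)$. By density, we may assume that $S \subset \rL^2(\cF_I(B))$ and $T \subset \rL^2(\cF_I(\cP))$ for a finite set $I \subset \N$.

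Put $J = \N \setminus I$, $\cQ_0 = \cF_J(B)$ and $\cQ = \cF_J(\cP)$. By \eqref{eq.iterate}, we have $\cM_0 = \cF_I(\cQ_0)$ and $\cM = \cF_I(\cQ)$. By Proposition \ref{prop.functor}, $\cQ_0 \subset \cQ$ is the inclusion of cores associated with the type ${\rm III_1}$ factors $N \subset P * N$. Let $u_n \in P * N$ be given by Lemma \ref{lem.move} for the free product state. Since $\theta$ fixes $u_n$, the map $\alpha_n = \cF_I(\Ad u_n)$ is an automorphism of the scaled algebra $\cM$.

On \eqref{eq.Fock}, $\alpha_n$ acts by the tensor powers of $\Ad u_n$. So Lemma \ref{lem.move}(1) implies that $\alpha_n \to \id$ pointwise on $\rL^2(\cF_I(B))$. The orthogonal projection onto $\alpha_n(\rL^2(\cM_0))$ acts by the tensor powers of the orthogonal projection onto $u_n \rL^2(\cQ_0) u_n^*$. By Lemma \ref{lem.move}(2), it tends to the identity pointwise on $\rL^2(\cF_I(\cP))$. We take $\alpha = \alpha_n$ with $n$ large.
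\end{proof}

\section{Singular elements in free product ${\rm II_1}$ factors}\label{sec.singular}

For $\cN = \C$, the following theorem is a known consequence of the solution of the Peterson--Thom conjecture \cite{Ha15, Ha20, BC22, HJK23}. Random matrix methods for free products also appear in \cite{HJNS19}.

\begin{thm}\label{thm.singular}
Let $(\cN,\tau)$ be a tracial von Neumann algebra that embeds into an ultraproduct of matrix algebras and that has a weakly dense, separable, unital, exact $C^*$-subalgebra $\cN_0$. Put $\cM = \cN * \rL(\F_\infty)$. Let $A \subset \cM$ be an abelian von Neumann subalgebra and let $\cQ \subset \cM$ be generated by a self-adjoint set $\cS$ of $A$-singular elements. For every nonzero projection $e \in \cQ$, at least one of the following holds.
\begin{itemize}
\item[$(1)$] $e \cQ e$ is amenable.
\item[$(2)$] $e \cQ e \prec_\cM \cN$.
\end{itemize}
\end{thm}

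We fix the following notation for the proof. Let $(s_i)_{i \in \N}$ be a standard free semicircular family generating $\rL(\F_\infty)$. The reduced free product $\cA = C^*(\cN_0, s_i : i \in \N)$ is exact \cite[Corollary 4.8.3]{BO08}. Choose a homomorphism from a countable free group $G$ to the unitary group of $\cN_0$ whose image generates $\cN_0$. Let $\Pol$ be the $*$-algebra freely generated by $\C G$ and self-adjoint variables $s_i$. We regard its elements as elements of $\cA$ when no confusion can arise. We may assume that $\cS = \{x_1,x_2,\ldots\}$ consists of contractions.

Consider a representation of $\Pol$ by bounded operators. We call a vector \emph{normal} if its vector functional comes from a normal functional on $\cM$. The normal vectors form a closed subspace that is invariant under $\Pol$ and under the commutant of $\Pol$. On this subspace, the representation extends to a normal representation of $\cM$. We use the same terminology for right actions, and for the pair $(\C G, \cN)$ in place of $(\Pol,\cM)$.

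\subsection{A bimodule coming from random matrices}

We need two facts about a tuple $X = (X_1,\ldots,X_r)$ of independent $D \times D$ GUE matrices, normalized by $\mathbb{E} \tr(X_i^2) = 1$. Distances are measured in the $2$-norm of the normalized trace $\tr$.

The first is Gaussian concentration. If two Borel sets $\cG_1, \cG_2$ are at distance at least $\eta$, then
\begin{equation}\label{eq.conc}
\mathbb{P}(X \in \cG_1) \, \mathbb{P}(X \in \cG_2) \leq \exp(-\eta^2 D^2/4) \; .
\end{equation}

The second is the theorem of Belinschi and Capitaine \cite{BC22} (see also \cite{CGH24}). If $X'$ is an independent copy of $X$, then almost surely, for every noncommutative polynomial $z$,
\begin{equation}\label{eq.strong}
\lim_{D \to \infty} \|z(X \ot 1, 1 \ot X')\| = \|z(s \ot 1, 1 \ot s)\|_{\min} \; .
\end{equation}
Injective $*$-homomorphisms are completely isometric, so \eqref{eq.strong} also holds for polynomials with matrix coefficients of a fixed size.

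\begin{prop}\label{prop.bimodule}
There exist a Hilbert space $\cK$ with commuting left and right actions of $\Pol$ by bounded operators, operators $\ell_i \in \rB(\cK)$ commuting with the right action, and a unit vector $\xi \in \cK$ such that
\begin{itemize}
\item[$(1)$] $s_i$ acts on the left by $\ell_i + \ell_i^*$, and $\ell_i^* y \ell_j = \delta_{ij} \tau(y) 1$ for all $y \in \C G$;
\item[$(2)$] $\langle a \xi, \xi \rangle = \tau(a) = \langle \xi a, \xi \rangle$ for all $a \in \Pol$, so that $\xi$ is left and right normal;
\item[$(3)$] $x \xi = \xi x$ for all $x \in \cQ$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $n \geq 1$ and put $\eps = 1/n$. It suffices to construct data satisfying (1), (2) and $\|x_j \xi - \xi x_j\| \leq 12 \eps$ for $j \leq n$, with the $s_i$ acting with norm at most $2$. Indeed, an ultraproduct over $n$ then satisfies (1) and (2). It also satisfies (3), because (2) allows us to approximate $x_j$ by polynomials uniformly in $n$.

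Choose $p_j \in \Pol$ with $\|p_j - x_j\|_2 < \eps$ for $j \leq n$. These polynomials involve only finitely many variables $s_1,\ldots,s_r$. Choose representations $\rho_k : G \to \mathcal{U}(d_k)$ with $\tr \circ \rho_k \to \tau$ pointwise. Given $k$, a multiple $D$ of $d_k$ and self-adjoint $D \times D$ matrices $X_i$, we write $p(X)$ for the evaluation of $p \in \Pol$ at $\rho_k \ot 1$ and $X$. There is an $\eta > 0$, independent of $k$ and $D$, such that $\|p_j(X) - p_j(X')\|_2 \leq \eps$ for all $j \leq n$ whenever $X, X'$ are $r$-tuples of operator norm at most $3$ and at distance at most $\eta$. Take $\delta > 0$ such that
$$(5/\eps)^{2 n \delta} \leq \exp(\eta^2/8) \; .$$

{\bf Step 1.} \emph{For all large $k$, the following holds with probability tending to $1$ as $D \to \infty$. For independent GUE tuples $X$ and $X'$, there is a unitary $w$ with $\|p_j(X) w - w p_j(X')\|_2 \leq 10 \eps$ for all $j \leq n$.}

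Since $x_1,\ldots,x_n$ are $A$-singular, there are projections $q_1,\ldots,q_m \in A$ with sum $1$ and a set $E \subset \{1,\ldots,m\}^2$ such that
$$\sum_{(a,b) \in E} \tau(q_a) \tau(q_b) < \delta \quad\text{and}\quad \Bigl\| x_j - \sum_{(a,b) \in E} q_a x_j q_b \Bigr\|_2 < \eps \quad\text{for all } j \leq n \; .$$
Let $\cG$ be the set of $r$-tuples $X$ of norm at most $3$ for which there are projections $Q_1,\ldots,Q_m \in \rM_D(\C)$ with sum $1$ such that, for all $j \leq n$,
$$\sum_{(a,b) \in E} \tr(Q_a) \tr(Q_b) < \delta \; , \quad \Bigl\| p_j(X) - \sum_{(a,b) \in E} Q_a p_j(X) Q_b \Bigr\|_2 < 3 \eps \; , \quad \|p_j(X)\|_2 < 2 \; .$$
These inequalities hold in $\cM$, and partitions of unity in a tracial ultraproduct can be lifted. So they can be achieved by every bounded matrix tuple whose law is close enough to that of the generators of $\cM$. By Voiculescu's asymptotic freeness \cite{VDN92}, for every large $k$, we get that $\mathbb{P}(X \in \cG) \to 1$ as $D \to \infty$.

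Up to unitary conjugacy, there are at most $(D+1)^m$ choices for $(Q_a)_a$. For each of them, the space $\sum_{(a,b) \in E} Q_a \rM_D(\C) Q_b$ has real dimension at most $2 \delta D^2$. So its ball of radius $2$ has an $\eps$-net with at most $(5/\eps)^{2 \delta D^2}$ elements. It follows that $\cG$ is covered by at most $(D+1)^m \exp(\eta^2 D^2/8)$ compact sets of the form
$$\cG_b = \bigl\{ X \bigm| \|X_i\| \leq 3 \text{ and } \|w p_j(X) w^* - b_j\|_2 \leq 4 \eps \text{ for some unitary } w \text{ and all } j \leq n \bigr\} \; .$$
For large $D$, one of these sets has probability at least $\exp(-\eta^2 D^2/6)$. By \eqref{eq.conc}, its $\eta$-neighborhood has probability at least $1 - \exp(-\eta^2 D^2/12)$. If $X$ and $X'$ lie in this neighborhood and have norm at most $3$, then both $(p_j(X))_j$ and $(p_j(X'))_j$ are unitarily conjugate to $(b_j)_j$ up to an error of $5 \eps$. This proves Step 1.

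{\bf Step 2.} \emph{Passage to the limit.}

Fix a large $k$ and put $d = d_k$. Let $(h_\beta)_\beta$ be a self-adjoint orthonormal basis of $\rM_d(\C)$ for the nonnormalized trace. A GUE matrix of size $D$ can be written as $X_i = d^{-1/2} \sum_\beta h_\beta \ot X_{i,\beta}$, where the $X_{i,\beta}$ are independent GUE matrices of size $D/d$. Let $\ell_{i,\beta}$ be the creation operators of an orthonormal family on a full Fock space, and put
\begin{align*}
\cA_k &= \rM_d(\C) \ot C^*(1, \ell_{i,\beta} + \ell_{i,\beta}^*) \; \subset \; \mathcal{T}_k = \rM_d(\C) \ot C^*(\ell_{i,\beta}) \; ,\\
\ell_i &= d^{-1/2} \sum_\beta h_\beta \ot \ell_{i,\beta} \; .
\end{align*}
Then $\ell_i^* y \ell_j = \delta_{ij} \tr(y) 1$ for all $y \in \rM_d(\C)$. We map $\Pol$ to $\cA_k$ by $\rho_k$ and by $s_i \mapsto \ell_i + \ell_i^*$. Under this map, the canonical trace of $\cA_k$ converges to $\tau$ as $k \to \infty$.

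Let $\rM_d(\C)$ and $X$ act on $\rL^2(\rM_D(\C))$ on the left, and let $\rM_d(\C)$ and $X'$ act on the right. The transpose of a GUE matrix is a GUE matrix, so \eqref{eq.strong} applies to these actions. We may thus choose realizations, along a sequence $D \to \infty$, that converge in law, satisfy \eqref{eq.strong} and satisfy the conclusion of Step 1. A limit point of the vector states given by the unitaries $w$ is then a state on $\cA_k \ot_{\min} \cA_k\op$ whose two marginals are the trace. Extend it to a state on $\mathcal{T}_k \ot_{\min} \cA_k\op$. Its GNS vector $\xi_k$ satisfies $\|p_j \xi_k - \xi_k p_j\| \leq 10 \eps$ for $j \leq n$.

The ultraproduct over $k$ of these GNS representations satisfies (1) and (2), as well as $\|x_j \xi - \xi x_j\| \leq 12 \eps$ for $j \leq n$.
\end{proof}

\subsection{The Wold decomposition}

In the second half of the proof, exactness is used as in Ozawa's proof of solidity \cite{Oz03}.

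\begin{proof}[Proof of Theorem \ref{thm.singular}]
Take $\cK$, $\ell_i$ and $\xi$ as in Proposition \ref{prop.bimodule}. Put $\cE_j = (\rL^2(\cN) \ot \ell^2(\N))^{\ot j}$ for $j \geq 0$. Then $\rL^2(\cM) = \bigoplus_{j \geq 0} \cE_j \ot \rL^2(\cN)$, where $\cN$ acts on the first tensor factor and where $s_i$ is the sum of the creation operator of $1 \ot \delta_i$ and its adjoint. We denote this creation operator by $\ell_i$ as well.

By Proposition \ref{prop.bimodule}(1), the formula
$$T_j(y_1 \ot \delta_{i_1} \ot \cdots \ot y_j \ot \delta_{i_j} \ot \zeta) = y_1 \ell_{i_1} \cdots y_j \ell_{i_j} \zeta \qquad (y_1,\ldots,y_j \in \C G)$$
defines isometries $T_j : \cE_j \ot \cK \to \cK$ that commute with the right action. Their ranges decrease with $j$. Let $\cK_\infty$ be the intersection of these ranges and let $\cK_0$ be the orthogonal complement of the range of $T_1$. Then
$$\cK = \cK_\infty \oplus \cK_f \quad\text{with}\quad \cK_f = \bigoplus_{j \geq 0} T_j(\cE_j \ot \cK_0) \; .$$
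Both summands are invariant under $\C G$, under $\ell_i$ and $\ell_i^*$, and under the right action. Write accordingly $\xi = \xi_\infty + \xi_f$. Both vectors are left and right normal, and both are $\cQ$-central.

{\bf Case 1.} Assume that $e \xi_f = 0$. We prove that (1) holds.

Identify $\cE_j$ with $\cE_j \ot 1 \subset \rL^2(\cM)$ and define the isometries
$$V_m = m^{-1/2} \sum_{j=1}^m T_j^* \; : \; \cK_\infty \to \rL^2(\cM) \ot \cK \; .$$
They intertwine the left actions of $\C G$. They also intertwine the right actions, where $\Pol$ acts on the second factor of the target. On $\cK_\infty$, we have $T_{j+1}^* \ell_i = (\ell_i \ot 1) T_j^*$ and $T_j^* \ell_i^* = (\ell_i^* \ot 1) T_{j+1}^*$. Hence $\|V_m s_i - (s_i \ot 1) V_m\| \leq 4 m^{-1/2}$, and thus $\|V_m a - (a \ot 1) V_m\| \to 0$ for all $a \in \Pol$.

Let $\cH \subset \cK_\infty$ be the $\cM$-$\cM$-bimodule of vectors that are left and right normal. Let $\cK^r \subset \cK$ be the subspace of right normal vectors. Since $V_m(\cH) \subset \rL^2(\cM) \ot \cK^r$, the representation of $\cA \odot \cA\op$ on $\cH$ is continuous for the minimal norm. As $\cA$ is exact, the same holds for $\cM \odot \cM\op$, by \cite[Lemma 9.2.9 and Theorem 9.3.1]{BO08}. The vector $e \xi = e \xi_\infty$ belongs to $\cH$ and satisfies $\langle a (e\xi) b, e \xi \rangle = \tau(ab)$ for all $a,b \in e \cQ e$. So the functional $a \ot b\op \mapsto \tau(ab)$ is continuous for the minimal norm, and $e \cQ e$ is amenable by \cite{Co75}.

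{\bf Case 2.} Assume that $e \xi_f \neq 0$. We prove that (2) holds.

Write $\cK_0 = \cK_0' \oplus \cK_0''$, where $\cK_0'$ consists of the vectors that are normal for the left action of $\C G$. This gives a decomposition $\cK_f = \cK_f' \oplus \cK_f''$ that is invariant under both actions of $\Pol$. Let $\xi''$ be the component of $\xi_f$ in $\cK_f''$. For every $a \in \Pol$, the vector $a \xi''$ is left normal. Its projection onto $\cK_0''$ is therefore normal for $\C G$, and hence is zero. By induction on $j$, the subspace $\Pol \cdot \cK_0''$ is dense in $\cK_f''$. So $\xi'' = 0$, and
$$\xi_f \in \cK_f' = \rL^2(\cM) \ot_\cN \cK_0' \; .$$
On this space, $\langle \cM, e_\cN \rangle$ acts normally and commutes with the right action of $\Pol$. It thus preserves the subspace of right normal vectors and commutes there with the right action of $\cM$. Since $e \xi_f$ is $e \cQ e$-central, it defines a nonzero normal positive functional on $e \langle \cM, e_\cN \rangle e$ that is $e \cQ e$-central. A suitable spectral projection of its density is nonzero, has finite trace and commutes with $e \cQ e$. So $e \cQ e \prec_\cM \cN$.
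\end{proof}

\section{Proof of the Main theorem}\label{sec.main}

We first relate the Lebesgue decomposition of $U$ to singular elements in the core.

\begin{lem}\label{lem.lebesgue}
Put $M = \Gamma(U)$, $P = \Gamma(U_\sg)$, $\cM = \core(M)$, $\cP = \core(P)$ and $A = \rL_{\vphi_U}(\R)$.
\begin{itemize}
\item[$(1)$] $\rL^2(\cM) \ominus \rL^2(\cP)$ is contained in a multiple of the coarse $\cP$-$\cP$-bimodule.
\item[$(2)$] If $A_1, A_2 \subset \cP$ are abelian subalgebras on which the trace is semifinite, then every $(A_1,A_2)$-singular element of $\cM$ belongs to $\cP$.
\item[$(3)$] The elements of $A$, the elements of the centralizer $M^{\vphi_U}$ and the $W(\xi)$ with $\xi \in K_{U_\sg}$ are $A$-singular. In particular, $M^{\vphi_U} \subset P$.
\end{itemize}
\end{lem}

\begin{proof}
If $U_\ac = 0$, statement (1) is empty. Otherwise it follows from Proposition \ref{prop.functor}(2) and \eqref{eq.Fock}. By (1), all vectors in $\rL^2(\cM) \ominus \rL^2(\cP)$ have an absolutely continuous spectral measure, so that they are orthogonal to all vectors with a singular spectral measure. This gives (2).

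Elements that commute with $A$ have spectral measures concentrated on the diagonal of $\R^2$. Let $Z \subset \R$ be a symmetric Lebesgue null set carrying the spectral measure of $U_\sg$. Since $\lambda_{\vphi_U}(t) W(\xi) \lambda_{\vphi_U}(t)^* = W(U_t \xi)$, the spectral measure of $W(\xi) r$ is concentrated on the null set $\{(x,y) \mid x - y \in Z\}$. This gives (3).
\end{proof}

\begin{prop}\label{prop.locate}
Assume that $M = \Gamma(U) = \Gamma(V)$ as von Neumann algebras, where $U_\ac \neq 0$ and $\dim V_\sg \geq 2$. Denote by $\cP$ and $\cQ$ the cores of $P = \Gamma(U_\sg)$ and $Q = \Gamma(V_\sg)$, viewed inside $\cM = \core(M)$. Then there is a countable family of nonzero partial isometries $v_j \in M$ with $\sum_j v_j^* v_j = 1$ and $v_j \cQ v_l^* \subset \cP$ for all $j,l$.
\end{prop}

\begin{proof}
By Proposition \ref{prop.functor}(2), we may write $\cM = \cF(\cP)$. Put $\psi = \vphi_V$ and $A = \rL_\psi(\R)$.

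{\bf Claim.} For every nonzero projection $q \in M^\psi$, there is a nonzero finite trace projection $r \in A$ such that $A q r \prec_\cM \cP$.

Assume that the claim fails for $q$. We first enlarge $\cP$ to a factor. Put $P_1 = P * N$, $\cP_1 = \core(P_1)$ and $\cM_1 = \cF(\cP_1) = \cM *_\cP \cP_1$. Both $\cP_1$ and $\cM_1$ are ${\rm II_\infty}$ factors.

Fix a nonzero finite trace projection $r \in A$. Take unitaries $w_i \in Aqr$ with $\|\rE_\cP(y^* w_i x)\|_2 \to 0$ for all $x,y \in \cM$. A dense $*$-subalgebra of $\cM_1$ is spanned by the products $x x_1$, where $x \in \cM$ and where $x_1$ belongs to $\cP_1$ or is a reduced word whose first letter lies in $\cP_1 \ominus \cP$. For two such products $x x_1$ and $y y_1$, freeness gives
$$\rE_{\cP_1}(y_1^* y^* w_i x x_1) = \rE_{\cP_1}(y_1^* \, \rE_\cP(y^* w_i x) \, x_1) \; ,$$
which tends to $0$ in $\|\cdot\|_2$. So $Aqr \nprec_{\cM_1} \cP_1$.

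Next, we check that Theorem \ref{thm.singular} applies to $r \cM_1 r$. Let $r_1 \in \rL(\R) \subset \cP_1$ be the indicator function of an open interval with $\Tr(r_1) = \Tr(r)$, and put $\cN = r_1 \cP_1 r_1$. The projections $r$ and $r_1$ are unitarily conjugate in $\cM_1$, and $r_1 \cM_1 r_1 = \cN * \rL(\F_\infty)$ by \eqref{eq.amplify}.

The free Araki--Woods factor $P_1$ is QWEP \cite{No04}. Hence so are its core and $\cN$, and $\cN$ embeds into an ultraproduct of matrix algebras (see \cite{Oz04}). The $C^*$-algebra $A_0$ generated by $1$ and the operators $W(\xi) \in P_1$ is exact, because it lies in a Cuntz--Toeplitz algebra. So $A_0 \rtimes \R$ is exact as well. Take a positive $f \in C_0(\R)$ whose support projection is $r_1$. Then $r_1$ and $f (A_0 \rtimes \R) f$ generate a separable, exact, weakly dense $C^*$-subalgebra of $\cN$.

Let $\cQ_r \subset r \cM r$ be generated by $Ar$, by $qr$ and by the elements $r W(\xi) r$ with $\xi \in K_{V_\sg}$. By Lemma \ref{lem.lebesgue}(3), these generators are $Ar$-singular and belong to $\cQ$. Since $q \cQ_r q$ contains $Aqr$, it does not intertwine into $\cP_1$. By Theorem \ref{thm.singular}, $q \cQ_r q$ is amenable. When $r$ increases to $1$, the algebras $q \cQ_r q$ increase and their union is dense in $q \cQ q$. So $q \cQ q$ is amenable, and hence so is $qQq$. Since $Q$ is a nonamenable factor, this is absurd. The claim is proved.

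By the claim, Theorem \ref{thm.HSV} and a maximality argument, we find nonzero partial isometries $v_j \in M$ and faithful normal positive functionals $\chi_j$ on $P$ such that
$$\sum_j v_j^* v_j = 1 \quad\text{and}\quad v_j \lambda_\psi(t) = \lambda_{\chi_j}(t) v_j \quad\text{for all } t \in \R \; .$$
Put $A_j = \rL_{\chi_j}(\R) \subset \cP$, and identify $A$ and all $A_j$ with $\rL^\infty(\R)$. The map $\zeta \mapsto v_j \zeta v_l^*$ transforms the $A$-$A$-bimodule structure of $\rL^2(\cM)$ into its $A_j$-$A_l$-bimodule structure. So if $x \in \cM$ is $A$-singular, then $v_j x v_l^*$ is $(A_j,A_l)$-singular, and thus belongs to $\cP$ by Lemma \ref{lem.lebesgue}(2).

Since $\sum_j v_j^* v_j = 1$, the set of $x \in \cM$ with $v_j x v_l^* \in \cP$ for all $j,l$ is a von Neumann algebra. By Lemma \ref{lem.lebesgue}(3), it contains a generating set of $\cQ$.
\end{proof}

\begin{proof}[Proof of the main theorem]
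Assume first that $V_\ac \neq 0$. In case (1), both $\Gamma(U)$ and $\Gamma(V)$ are isomorphic with $N$, by Theorem \ref{thm.absorb}. In case (2), Proposition \ref{prop.functor} gives
$$\Gamma(U) \cong \Gamma(U_\sg) * N \cong \Gamma(V_\sg) * N \cong \Gamma(V) \; .$$

Conversely, assume that $M = \Gamma(U) = \Gamma(V)$. We keep the notation $P$, $Q$, $\cP$, $\cQ$, $\cM$ and $A$ of Proposition \ref{prop.locate} and its proof.

Suppose that $\dim V_\sg \geq 2$ and take $(v_j)$ as in Proposition \ref{prop.locate}. Then $v_1 Q v_1^* \subset \cP^\theta = P$. Since $v_1^* v_1 \in Q$ and $Q$ is a nonamenable factor, $P$ is not abelian. So $\dim U_\sg \geq 2$.

Put $p = v_1 v_1^* \in P$. If $V_\ac$ were zero, we would have $Q = M$ and thus $pMp \subset P$. This is impossible: for $0 \neq \xi \in K_{U_\ac}$, the element $p W(\xi) p$ is nonzero and has conditional expectation zero onto $P$. So $V_\ac \neq 0$.

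We can now apply Proposition \ref{prop.locate} with the roles of $U$ and $V$ exchanged. This gives partial isometries $w_k \in M$ with $\sum_k w_k^* w_k = 1$ and $w_k \cP w_m^* \subset \cQ$. We prove that $w_k v_j \in Q$ for all $k,j$.

Let $Y$ be the column with entries $w_k v_j$. Then $Y^* Y = 1$, and $\rho(a) = Y a Y^*$ belongs to $\cQ \ovt \rB(\ell^2)$ for all $a \in \cQ$. Let $Y_0$ be the column with entries $w_k v_j - \rE_\cQ(w_k v_j)$. Since $Y a = \rho(a) Y$, also $Y_0 a = \rho(a) Y_0$. Fix a finite trace projection $r \in A$ and unitaries $a_n \in Ar$ that tend to $0$ weakly. The vector $\zeta = Y_0 r$ belongs to $(\rL^2(\cM) \ominus \rL^2(\cQ)) \ot \ell^2$ and satisfies $\rho(a_n) \zeta a_n^* = \zeta$. By Lemma \ref{lem.lebesgue}(1), this bimodule is contained in a multiple of the coarse one, so that $\langle \rho(a_n) \zeta a_n^*, \zeta \rangle \to 0$. Thus $\zeta = 0$. As $r$ is arbitrary, we get $w_k v_j \in \cQ \cap M = Q$.

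For every $x \in P$, it follows that
$$v_1^* x v_1 = \sum_{k,m} (w_k v_1)^* \, (w_k x w_m^*) \, (w_m v_1) \in Q \; .$$
So $v_1 Q v_1^* = pPp$. The factors $P$ and $Q$ thus have conjugate nonzero corners, and they are stably isomorphic. This gives (2) and the last assertion of the theorem.

Suppose finally that $\dim V_\sg \leq 1$. Then $V_\ac \neq 0$, because $M$ is not abelian. If we had $\dim U_\sg \geq 2$, the previous case with $U$ and $V$ exchanged would give $\dim V_\sg \geq 2$. So (1) holds.
\end{proof}

\section{Further remarks}

The factor $N$ can be recognized, among free Araki--Woods factors, from its continuous core alone.

\begin{cor}\label{cor.core}
For an orthogonal representation $U$ of $\R$, the following are equivalent.
\begin{itemize}
\item[$(1)$] $\Gamma(U) \cong \Gamma(\lambda)$.
\item[$(2)$] $\core(\Gamma(U)) \cong \rL(\F_\infty) \ovt \rB(\ell^2)$.
\item[$(3)$] $U_\ac \neq 0$ and $\dim U_\sg \leq 1$.
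\end{itemize}
\end{cor}

\begin{proof}
The implication $(3) \Rightarrow (1)$ is part of the main theorem, and $(1) \Rightarrow (2)$ is proved in \cite{Sh97a}. Assume (2). By \cite{Ra92}, every nonzero finite corner of the core is isomorphic with $\rL(\F_\infty)$. For a finite trace projection $r \in A = \rL_{\vphi_U}(\R)$, the algebra generated by $Ar$ and the elements $r W(\xi) r$, $\xi \in K_{U_\sg}$, is diffuse. By Theorem \ref{thm.singular} with $\cN = \C$, it is amenable. Letting $r$ increase to $1$, we find that $\Gamma(U_\sg)$ is amenable. So $\dim U_\sg \leq 1$. Since $\Gamma(U)$ is not abelian, $U_\ac \neq 0$.
\end{proof}

Theorem \ref{thm.absorb} also characterizes amenability.

\begin{cor}
A finite von Neumann algebra $P$, with any faithful normal state, is amenable if and only if $P * \Gamma(\lambda) \cong \Gamma(\lambda)$.
\end{cor}

\begin{proof}
One direction is Theorem \ref{thm.absorb}. For the other, let $\tau$ be a faithful normal tracial state on $P$. Then $P$ lies in the centralizer of $\tau \circ \rE_P$. By \cite[Corollary C]{HSV16}, all centralizers of $\Gamma(\lambda)$ are amenable.
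\end{proof}

\begin{rem}
Every stable isomorphism invariant of $\Gamma(U_\sg)$ is now an invariant of $\Gamma(U)$, as soon as $\dim U_\sg \geq 2$. An example is the weakest topology on $\R$ making $U_\sg$ continuous, which is the $\tau$-invariant of $\Gamma(U_\sg)$ (see \cite{Va04}). The $\tau$-invariant of $\Gamma(U)$ itself is the usual topology whenever $U_\ac \neq 0$.

When there is no singular continuous spectrum, the classification is explicit. Combining the main theorem with \cite{Sh96} and with the isomorphism of all free group factors \cite{OA26}, the factors $\Gamma(U)$ with $U_\ac \neq 0$ and $U_\sg$ almost periodic are classified by two data: the group generated by the eigenvalues, and whether or not $\dim U_\sg \leq 1$.
\end{rem}

\begin{rem}
Our rigidity argument needs an absolutely continuous part, because the concentration inequality \eqref{eq.conc} has to be compared with a microstate count of smaller order. We leave open whether $\Gamma(U)$ remembers its free quasi-free state for every singular continuous $U$. By the main theorem, a positive answer would imply that, for weakly mixing $U$, the factor $\Gamma(U)$ always remembers the pair $(\Gamma(U_\sg),\vphi_{U_\sg})$.
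\end{rem}

\end{document}
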